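\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref,cleveref}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\bS}{\mathbf S}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\Neel}{\mathsf N}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}

\title{A single hole makes the Fermi-Hubbard model QMA-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The half-filled Fermi-Hubbard model on a bipartite graph was recently shown to admit a polynomial-time classical algorithm for its ground energy. We prove that removing one electron makes the same problem QMA-complete. This holds for the textbook Hamiltonian on regions of the square lattice, with equal hopping on all bonds, equal interaction on all sites, and no potentials or fields. The input is only the region and the interaction strength. Hardness persists at every fixed doping up to $1/16$, and for the attractive model with an odd number of electrons. We also prove that estimating the photoemission spectrum of the half-filled model in a weak staggered field is BQP-complete. Thus one family of sign-problem-free Lee-Yang Hamiltonians has thermodynamics that is classically easy, a spectral function that captures the full power of quantum computation, and a charge gap that is QMA-hard.
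\end{abstract}

\tableofcontents

\section{Introduction}

The Fermi-Hubbard model is the standard test case for algorithms that simulate correlated electrons. Its most important regime is the doped one, with slightly fewer electrons than sites, which is the regime associated with high-temperature superconductivity~\cite{ABKR}. Numerical experience separates this regime sharply from half filling. Quantum Monte Carlo works well at half filling on a bipartite lattice, and it develops a sign problem upon doping. For this reason the doped model is a leading target for quantum computers.

One side of this picture is now a theorem. Rayudu, Takahashi, Parekh and Zhao~\cite{RTPZ} gave a randomized polynomial-time algorithm for the free energy and the ground energy of attractive fermions with Kramers symmetry. Their class contains the half-filled repulsive Hubbard model on every bipartite graph. Their result raises two questions. First, is the doped model intrinsically hard, or might a better algorithm reach it too, at least when the holes are few? Second, now that the thermodynamics at half filling is classically easy, does the half-filled ground state leave anything for a quantum computer to do?

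Existing hardness results do not answer either question. They program the model through site-dependent magnetic fields~\cite{SV}, or through bond-dependent hopping on a nonbipartite graph~\cite{OIWF}. Both constructions work at half filling, so their hardness comes from the added structure and says nothing about doping.

We answer both questions for the uniform model in two dimensions.

\begin{theorem*}[Informal]
Consider the Hubbard model with unit hopping and uniform interaction $U$ on a finite region $\Lambda$ of the square lattice, where $\Lambda$ and $U$ are the input. Estimating its lowest energy with $|\Lambda|-1$ electrons is QMA-complete. Estimating the photoemission spectrum of its half-filled ground state, in a weak staggered field, is BQP-complete.
\end{theorem*}

\subsection{Main results}

For a finite set $\Lambda\subset\mathbb Z^2$, let
\begin{equation}\label{eq:H}
H(\Lambda,U,h)=-\sum_{\langle xy\rangle\subset\Lambda,\ \sigma}\bigl(c_{x\sigma}^\dagger c_{y\sigma}+c_{y\sigma}^\dagger c_{x\sigma}\bigr)
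+U\sum_{x\in\Lambda}\bigl(n_{x\up}-\tfrac12\bigr)\bigl(n_{x\dn}-\tfrac12\bigr)
-h\sum_{x\in\Lambda}(-1)^x(n_{x\up}-n_{x\dn}).
\end{equation}
The first sum runs over all nearest-neighbor pairs in $\Lambda$, and $(-1)^x$ is $+1$ on even sites and $-1$ on odd sites. Let $E_k$ be the lowest eigenvalue of $H(\Lambda,U,0)$ with $k$ \emph{holes}, that is, with $|\Lambda|-k$ electrons. By \emph{estimating} an energy we mean deciding whether it is at most $a$ or at least $b$, given $b-a\ge1/\mathrm{poly}(|\Lambda|)$. All numerical inputs are polynomially bounded.

For $U>0$, the minimum of $E_k$ over $k$ is attained at $k=0$~\cite[Section~3B]{Lieb}. Hence estimating $E_0$ is in BPP by~\cite{RTPZ}. Our main result concerns the next sector.

\begin{theorem}[One hole]\label{thm:QMA}
Given a connected region $\Lambda\subset\mathbb Z^2$ and $U>0$, estimating $E_1$ is QMA-complete.
\end{theorem}

The other natural ways of leaving the easy regime are just as hard.

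\begin{corollary}\label{cor:variants}
Given $\Lambda\subset\mathbb Z^2$ and $U>0$, estimating each of the following is QMA-complete.
\begin{enumerate}
\item[(i)] The ground energy over all particle numbers of $H(\Lambda,U,0)+\mu\sum_{x,\sigma}n_{x\sigma}$, for a given $\mu$.
\item[(ii)] The energy $E_k$ with $k=\lfloor\delta|\Lambda|\rfloor$, for any fixed rational doping $0<\delta\le1/16$.
\item[(iii)] The lowest energy of the attractive model $H(\Lambda,-U,0)$ with $|\Lambda|-1$ electrons, for even $|\Lambda|$.
\end{enumerate}
Moreover, estimating the charge gap $E_1+E_{-1}-2E_0$ of the half-filled model is QMA-hard.
\end{corollary}

For $U,h>0$, the Hamiltonian $H=H(\Lambda,U,h)$ has a unique ground state $\Omega$~\cite{RMZT}. Call its energy $E_{\rm gs}$. The \emph{integrated photoemission spectrum} at a site $x$ is
\begin{equation}
\mathcal A_x(E)=\bigl\|\mathbf 1_{(-\infty,E]}(H-E_{\rm gs})\,c_{x\up}\Omega\bigr\|^2 .
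\end{equation}

\begin{theorem}[Photoemission]\label{thm:BQP}
The following promise problem is BQP-complete. The input is a connected region $\Lambda$, a site $x$, and numbers $U,h,a,b,q_1,q_2$ with $U,\,h,\,b-a,\,q_1-q_2\ge1/\mathrm{poly}(|\Lambda|)$. Decide whether $\mathcal A_x(a)\ge q_1$ or $\mathcal A_x(b)\le q_2$.
\end{theorem}

No guiding state is supplied in \cref{thm:BQP}, and no spectral gap is promised. The free energy of every Hamiltonian in this theorem can be estimated classically by~\cite{RTPZ}, because the particle-hole transformation turns the staggered field into a spin-independent potential.

\subsection{Related work}

\paragraph{Efficient algorithms.}
The algorithm of~\cite{RTPZ} builds on the work of Chen and Liu~\cite{CL}. See~\cite{YZS} for related classical algorithms for fermionic ground energies. On the quantum side, Lee-Yang theorems yield a spectral gap in an external field, and hence efficient ground state preparation. This was shown for spins in~\cite{RT,BGLW} and for fermions in~\cite{RMZT}. We use the last result for the containment in \cref{thm:BQP}.

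\paragraph{Hardness of Hubbard models.}
The closest earlier results are the QMA-completeness theorems of Schuch and Verstraete~\cite{SV} and of O'Gorman, Irani, Whitfield and Fefferman~\cite{OIWF} mentioned above. For bosons, Childs, Gosset and Webb~\cite{CGW} proved QMA-completeness with uniform hopping on general graphs. To our knowledge, no such result was known for fermions with uniform hopping and no fields, or for a single hole in an otherwise easy model. Our reduction starts from the Heisenberg model with couplings of both signs, which is QMA-complete by Cubitt and Montanaro~\cite{CM}. Troyer and Wiese~\cite{TW} showed that a generic solution of the sign problem is NP-hard. Jordan, Gosset and Love~\cite{JGL} showed that excited energies of stoquastic Hamiltonians can be QMA-hard, which is a precedent for our statement about the charge gap.

\paragraph{BQP-complete problems.}
Spectral measures of sparse matrices~\cite{JW} and guided ground energy problems~\cite{GL} are known to give BQP-complete problems. Scattering of prepared wave packets on graphs is universal for quantum computation, including in the Hubbard model~\cite{CGW2,BHST}. In these works the initial state is part of the construction. In \cref{thm:BQP} it is the ground state of the system.

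\paragraph{Ingredients.}
It is classical that a moving hole permutes spins and thereby induces magnetic interactions. This is the basis of Nagaoka's theorem~\cite{Nag,Tas} and of kinetic antiferromagnetism~\cite{HS}. Writing a matrix as a sum over paths in an acyclic graph goes back to Valiant~\cite{Val}. We also use mediator gadgets~\cite{OT,PM} and Feynman's clock~\cite{Fey}. Our contributions are the one-hole gadget of \cref{sec:hole}, the embedding of \cref{sec:embed}, which removes all weights, and a computation in \cref{sec:bqp} that starts from the N\'eel state.

\subsection{Discussion}

Unless QMA equals BPP, the algorithm of~\cite{RTPZ} has no general extension to even one hole. Unless QMA equals BQP, no quantum algorithm finds the doped ground energy in general either. What a quantum computer can do is resolve the doped states that are reached from half filling by removing an electron. \Cref{thm:BQP} shows that no efficient classical algorithm does this unless BQP equals BPP.

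These are worst-case statements at inverse-polynomial precision. Our hard regions are irregular, and the regions for \cref{cor:variants}(ii) are disconnected. The interaction $U$ in the hard instances is inverse-polynomially small compared with the hopping, although it is large compared with the width of the band that the hole occupies. We do not prove hardness for the uniform model at a fixed value of $U$, or for rectangular regions. The first of these seems to us the natural next problem.

\section{Technical overview}

\subsection{A hole programs the spins}

At half filling and strong coupling, the spins interact through superexchange, which is always antiferromagnetic. On a bipartite graph this is unfrustrated. A hole supplies a second mechanism. If it moves on a tree, it never changes the order of the spins, so all spin states have the same energy. If we add a weak edge that closes a $4$-cycle, the hole can cyclically permute three spins. To first order this gives a Heisenberg interaction whose sign is set by the sign of the weak edge. With a double star as the tree, one hole generates any bipartite Heisenberg Hamiltonian with couplings of both signs.

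\subsection{The shape of the region programs the hopping}

The double star needs a nonplanar hopping matrix $B$ with prescribed entries. We obtain it from an unweighted region $\Lambda$ by linear algebra. The zero-energy Schr\"odinger equation on a bipartite graph can be read as a linear circuit. A junction adds amplitudes, a wire multiplies by a sign that depends on its length modulo $4$, and a ring of ten sites multiplies by $1/2$. We lay out a planar circuit for $B$ and attach a chain of $\ell$ rings to each input and output. The adjacency matrix of $\Lambda$ then has one near-zero mode at the end of each chain, and these modes hop among themselves by a multiple of $4^{-\ell}B$. All other modes form a gapped Fermi sea. We choose $U$ far above the hopping of the near-zero modes and far below this gap.

\subsection{Photoemission starts a computation}

A weak staggered field puts the near-zero modes in the N\'eel state. Removing an electron at a center of the double star switches on the programmed Heisenberg Hamiltonian. The bottom of the photoemission spectrum is then the spectral measure of that Hamiltonian in the N\'eel state. We choose the couplings so that this measure records whether a quantum circuit accepts.

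\section{Perturbation theory}\label{sec:pert}

Our reductions track the lowest eigenvalue $\lmin$ and the amplitude
\begin{equation}
\alpha_H(\xi;E)=\|\mathbf 1_{\le E}(H)\,\xi\|
\end{equation}
of a vector $\xi$ below the energy $E$. All vectors below have norm $O(1)$.

\begin{definition}
The pair $(H,\xi)$ is \emph{$\varepsilon$-close} to $(K,\zeta)$ \emph{below} $\Gamma$ if, for all $E\le\Gamma$,
\begin{equation}
\alpha_K(\zeta;E-\varepsilon)-\varepsilon\ \le\ \alpha_H(\xi;E)\ \le\ \alpha_K(\zeta;E+\varepsilon)+\varepsilon .
\end{equation}
We omit $\Gamma$ when it is infinite.
\end{definition}

\begin{lemma}\label{lem:intertwine}
If $Y$ is an isometry and $\|HY-YK\|\le\varepsilon^2$, then $(H,Y\zeta)$ is $O(\varepsilon)$-close to $(K,\zeta)$.
\end{lemma}

\begin{proof}
This is the argument of Davis and Kahan~\cite{DK}. Let $X=\mathbf 1_{\le E}(H)\,Y\,\mathbf 1_{>E+\varepsilon}(K)$ and $R=XK-HX$, so that $\|R\|\le\varepsilon^2$. Then $X=\int_0^\infty e^{sH}Re^{-sK}ds$, and the integrand has norm at most $\varepsilon^2e^{-s\varepsilon}$. Hence $\|X\|\le\varepsilon$, which gives the upper bound. The same estimate for $\mathbf 1_{\le E-\varepsilon}(K)\,Y^\dagger\,\mathbf 1_{>E}(H)$ gives the lower bound.
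\end{proof}

\begin{lemma}[Schrieffer-Wolff transformation {\cite[Section~3]{BDL}}]\label{lem:SW}
Let $H=H_0+V$ with $H_0,V$ Hermitian. Let $P$ project onto the kernel of $H_0$, let all other eigenvalues of $H_0$ have modulus at least $\Delta$, and let $\|V\|\le\Delta/32$. Then there is a unitary $W$ with $\|W-1\|=O(\|V\|/\Delta)$ such that $WPW^\dagger$ is the spectral projector of $H$ for $[-\Delta/2,\Delta/2]$ and
\begin{equation}\label{eq:SW}
PW^\dagger HWP=PVP-PVH_0^{-1}VP+O(\|V\|^3/\Delta^2).
\end{equation}
Here $H_0^{-1}$ is the inverse on the complement of the kernel.
\end{lemma}

\begin{lemma}[Gadget step]\label{lem:step}
In this setting, suppose that $\|V\|/\Delta\le\varepsilon$ and that \cref{eq:SW} is within $\varepsilon^2$ of a Hermitian operator $K$ on the range of $P$.
\begin{enumerate}
\item[(a)] If $P\xi=\xi$, then $(H,\xi)$ is $O(\varepsilon)$-close to $(K,\xi)$.
\item[(b)] If $H_0\succeq0$, then $|\lmin(H)-\lmin(K)|\le\varepsilon^2$, and $(H,\xi)$ is $O(\varepsilon)$-close to $(K,P\xi)$ below $\Delta/2$ for every $\xi$.
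\end{enumerate}
\end{lemma}

\begin{proof}
Apply \cref{lem:intertwine} with $Y=WP$. Part (a) follows from $\|W\xi-\xi\|=O(\varepsilon)$. In part (b), the range of $Y$ contains all eigenvectors of $H$ with eigenvalue at most $\Delta/2$. So we may replace $\xi$ by $WPW^\dagger\xi$, which is within $O(\varepsilon)$ of $YP\xi$.
\end{proof}

In a \emph{first-order step}, $V$ is fixed, $\Delta$ is large, and $K=PVP$. In a \emph{second-order step}, $H_0=\Delta H_0'$ and $V=V_1+\sqrt\Delta\,V_2$, where $[V_1,P]=0$ and $PV_2P=0$. Then $K=PV_1P-PV_2(H_0')^{-1}V_2P$. In both cases a polynomially large $\Delta$ achieves any prescribed inverse-polynomial error below any prescribed polynomial $\Gamma$. Errors add when steps are composed. Each reduction uses a constant number of steps, and we choose their parameters one after another, starting from the target Hamiltonian. All parameters therefore stay polynomially bounded. Additive constants in a Hamiltonian are efficiently computable, and we absorb them into the thresholds.

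\section{One hole on a double star}\label{sec:hole}

Let $B$ be a real symmetric matrix on $m$ sites, each labeled even or odd, with $B_{ij}=0$ for sites of equal parity. We call such a matrix \emph{bipartite}. For $0\le k\le m$, let $K_k(B)$ be the compression of
\begin{equation}
\sum_{i,j,\sigma}B_{ij}\,d_{i\sigma}^\dagger d_{j\sigma}
\end{equation}
to the states with $m-k$ electrons and no doubly occupied site. This is the Hubbard model with infinite repulsion and $k$ holes. Note that $K_0(B)=0$. The \emph{N\'eel state} $\Neel$ has spin $\up$ on every even site and spin $\dn$ on every odd site.

A \emph{bipartite Heisenberg Hamiltonian} acts on two disjoint sets $I,J$ of spins $1/2$ by
\begin{equation}\label{eq:heis}
K=\sum_{i\in I,\ j\in J}g_{ij}\,\bS_i\cdot\bS_j ,
\end{equation}
with polynomially bounded real couplings of either sign. Its N\'eel state, also written $\Neel$, is $\dn$ on $I$ and $\up$ on $J$.

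\begin{proposition}\label{prop:hole}
Given $K$ as in \cref{eq:heis}, an inverse-polynomial $\varepsilon$ and a polynomial $\Gamma$, we can efficiently compute a bipartite integer matrix $B$, an even site $o$, and numbers $M>0$, $C$, $\mu_0$ and $\kappa\in[1/3,1]$ with the following properties. The graph of $B$ is connected, its order $m$ is even, and all quantities are polynomially bounded. With $K'=K_1(B)/M-C$,
\begin{enumerate}
\item[(a)] $|\lmin(K')-\lmin(K)|\le\varepsilon$;
\item[(b)] $(K',d_{o\up}\Neel)$ is $\varepsilon$-close to $(K,\kappa\Neel)$ below $\Gamma$;
\item[(c)] $\lmin(K_k(B))-\mu_0k$ is smaller at $k=1$ than at any other $0\le k\le m$, by at least $1$.
\end{enumerate}
\end{proposition}

\begin{proof}
By adding uncoupled spins, we may assume that $|I|=|J|=n\ge3$ and that some spin $j_*\in J$ is uncoupled.

\paragraph{The tree.}
Take an even site $o$ and an odd site $o'$, joined by an edge. Attach the elements of $I$ as leaves to $o$, and those of $J$ as leaves to $o'$. Thus $m=2n+2$. The adjacency matrix $A_{\rm tr}$ of this tree has nonzero eigenvalues $\pm\theta$ and $\pm(\theta-1)$, where $\theta>0$ solves $\theta^2=\theta+n$. So its top eigenvalue is simple, with gap $1$. The positive unit eigenvector $\psi$ takes one value $\psi_*$ on all leaves, and
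\begin{equation}
\psi_*^2=\frac1{2(\theta^2+n)},\qquad \psi_o^2=\theta^2\psi_*^2>\frac14 .
\end{equation}
Let $\tilde B$ have entry $-T$ on each tree edge, and entry $-w_{ij}/\psi_*^2$ on the \emph{chord} between $i\in I$ and $j\in J$. It is bipartite. We choose $w_{ij}$ and $T$ below.

\paragraph{Motion of the hole.}
Following~\cite{Tas}, define the state with a hole at $x$ and spins $s_y$ elsewhere as $d_{xs_x}\prod_yd^\dagger_{ys_y}\ket{\rm vac}$, with the product in a fixed order. It does not depend on the auxiliary value $s_x$. In this basis, moving the electron at $y$ into the hole at $x$ has matrix element $-\tilde B_{xy}$.

Now label each tree edge by the spin at its endpoint farther from the hole. Name each leaf edge after its leaf, and call the middle edge $0$. This identifies the one-hole space with $\mathbb C^m\otimes(\mathbb C^2)^{\otimes(2n+1)}$. A hop along a tree edge changes no label. When the hole hops along the chord from $i$ to $j$, the edges $i,0,j$ receive the old labels of $j,i,0$ respectively, and no other label changes. Call this cyclic permutation $C_{ij}$. Then
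\begin{equation}
K_1(\tilde B)=T A_{\rm tr}\otimes1+\frac1{\psi_*^2}\sum_{i,j}w_{ij}\bigl(\ket j\bra i\otimes C_{ij}+\mathrm{h.c.}\bigr).
\end{equation}
The ground vector of $A_{\rm tr}$ is $\tilde\psi_x=(-1)^x\psi_x$. A first-order step with $H_0=T(A_{\rm tr}+\theta)\succeq0$ puts the hole in $\tilde\psi$. Since $\tilde\psi_i\tilde\psi_j=-\psi_*^2$, it leaves the spin Hamiltonian $-\sum w_{ij}(C_{ij}+C_{ij}^{-1})$.

The antisymmetrizer of three spins $1/2$ vanishes. So $C_{ij}+C_{ij}^{-1}=Q_{ij}-1$, where
\begin{equation}
Q_{ij}=2\bigl(\bS_i\cdot\bS_0+\bS_0\cdot\bS_j+\bS_i\cdot\bS_j\bigr)+\tfrac32
\end{equation}
is the sum of the three transpositions. By choosing the $w_{ij}$ we therefore obtain any real linear combination of the $Q_{ij}$, up to a constant.

\paragraph{Removing the middle spin.}
Fix three spins $1,2,3\in I$ and put $\mathbf R=\bS_0+\bS_{j_*}$. Then
\begin{equation}
L=Q_{1j_*}+Q_{2j_*}+Q_{3j_*}=3\mathbf R^2+2\,\mathbf R\cdot(\bS_1+\bS_2+\bS_3).
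\end{equation}
This operator commutes with $\mathbf R^2$. It vanishes when $0$ and $j_*$ form a singlet. When they form a triplet it is at least $6-5=1$, because the scalar product of a spin $1$ with a spin at most $3/2$ is at least $-5/2$. We choose the linear combination $\Delta L+\frac12\sum g_{ij}Q_{ij}$. In the singlet, $\bS_0$ has zero expectation. So a first-order step with $H_0=\Delta L$ leaves $K$ plus a constant.

Finally, let $B$ be $M\tilde B$ rounded to integers, for a polynomially large $M$. Then $\|K_k(B)/M-K_k(\tilde B)\|=O(m^2/M)$. Part (a) follows from \cref{lem:step}(b).

The vector $d_{o\up}\Neel$ has the hole at $o$, the label $\dn$ on $I\cup\{0\}$, and the label $\up$ on $J$. Projecting the hole onto $\tilde\psi$ gives a factor $\psi_o$. Projecting $0$ and $j_*$ onto the singlet gives a factor $\pm1/\sqrt2$. Part (b) follows from \cref{lem:intertwine,lem:step}, with $\kappa=\psi_o/\sqrt2$.

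\paragraph{More holes.}
Take $T$ so large that the chords contribute at most $T/(200m)$ in norm to every $K_k(\tilde B)$. Consider a unit vector with $k\ge2$ holes. Record the norm of its component for each set of hole positions, and regard the result as a symmetric unit vector $F\in(\mathbb C^m)^{\otimes k}$ supported on distinct positions. By the Cauchy-Schwarz inequality, the energy of the tree edges is at least $-T\langle F,A^{(k)}F\rangle$, where $A^{(k)}$ is the sum of $A_{\rm tr}$ over the $k$ tensor factors.

The top eigenvalue of $A^{(k)}$ is $k\theta$, with eigenvector $\psi^{\otimes k}$ and gap $1$. This eigenvector has weight at least $\psi_o^4\ge1/16$ on coinciding positions. Hence $\langle F,A^{(k)}F\rangle\le k\theta-1/16$. Let $\tilde\mu=-T\theta+T/(50m)$. Then $\lmin(K_k(\tilde B))-\tilde\mu k$ is zero for $k=0$, at most $-3T/(200m)$ for $k=1$, and at least $T/16-T/200-T/50>0$ for $k\ge2$. Part (c) follows with $\mu_0=M\tilde\mu$.
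\end{proof}

\section{Embedding in the square lattice}\label{sec:embed}

Throughout this section, $B$ is a bipartite integer matrix on $m$ sites with connected graph. Let $w=\sum_{i,j}|B_{ij}|$, let $\ell$ be a positive even integer, and let $\eta=2^{-\ell}$. The letter $p$ denotes a polynomial in $w$ and $\ell$ that may change from line to line. For any fixed $s>0$, we can make $p\eta^s$ smaller than a prescribed inverse polynomial while keeping $1/\eta$ polynomially bounded.

\subsection{Linear circuits as regions}

\begin{lemma}\label{lem:region}
In time $p$ we can construct a connected region $\Lambda\subset\mathbb Z^2$, with $|\Lambda|-m$ even, and \emph{terminals} $x_1,\dots,x_m\in\Lambda$, where $x_i$ has the parity of $i$. The adjacency matrix $A$ of $\Lambda$ has the following properties.
\begin{enumerate}
\item[(a)] Its principal submatrix $D$ on the nonterminals is invertible, and $\|D^{-1}\|\le p$.
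\item[(b)] Let $u_i$ be the unique vector such that $u_i(x_j)=\delta_{ij}$ and $Au_i$ vanishes on the nonterminals. Then $u_i$ is supported on the sublattice of $x_i$, and $(Au_i)(x_j)=\eta^2B_{ij}$.
\item[(c)] There are vectors $\chi_i$ with disjoint supports such that $\|u_i-\chi_i\|\le p\eta$ and
\begin{equation}
\chi_i(x_i)=1,\qquad\sum_x\chi_i(x)^2=4+O(\eta^2),\qquad\sum_x\chi_i(x)^4=\frac{12}5+O(\eta^2).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We build a planar circuit, draw it in the lattice, and attach a chain of rings to each of its ends.

\paragraph{A planar circuit.}
A linear circuit is a directed acyclic graph whose arcs have gains $\pm1$. The signal at a node is the sum of the signals at its predecessors, each multiplied by the gain of its arc. We build a circuit with an input port for each even $i$ and an output port for each odd $j$, such that the total gain from $i$ to $j$ is $-B_{ij}$. Copy input $i$ with a binary tree, run $|B_{ij}|$ wires of the appropriate sign toward output $j$, and add them there with another binary tree. We arrange that ports have degree one and that all other nodes have degree at most three.

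Draw the circuit from left to right. Replace each crossing of two wires by the planar sequence of copies and additions
\begin{equation}
(x,y)\to(x,x,y,y)\to(x,s,y)\to(x,s,s,y)\to(s-x,\,s-y)=(y,x),\qquad s=x+y .
\end{equation}
The result is planar and acyclic, and it has $O(w^2)$ nodes. A unit signal injected at any node produces signals of size $O(w)$ everywhere. Indeed, it leaves its own crossing, if any, with size $O(1)$, and all later crossings transmit it exactly.

Split each node other than a port into an odd \emph{entry} vertex, carrying its incoming arcs, and an even \emph{exit} vertex, carrying its outgoing arcs. Join the two by an \emph{internal} edge. Declare input ports even and output ports odd. This gives a planar bipartite graph of maximum degree three.

\paragraph{Drawing the circuit.}
Such a graph can be drawn efficiently on a grid of polynomial size, with its edges as internally disjoint lattice paths~\cite{TT}. Magnify the drawing by the even factor $100\ell$. All vertices now lie on even sites, and the drawing is an induced subgraph of $\mathbb Z^2$. We make two local changes, both of which keep it induced.

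First, we move each odd vertex by one step. For a port, shorten its path by one. Any other odd vertex moves from $(0,0)$ to $(1,0)$ in local coordinates. Its horizontal paths are lengthened or shortened by one, and a vertical path is rerouted along $(1,0),\dots,(1,\pm3),(0,\pm3)$. Every path now has odd length $2r+1$. We call $(-1)^r$ the \emph{sign} of the path.

Second, we set the signs. Replacing the site $(0,0)$ of a horizontal stretch by $(-1,1),(0,1),(1,1)$ lengthens the path by two and flips its sign, and likewise for a vertical stretch. We give each internal edge the sign $+1$, and each arc the sign opposite to its gain.

To see that this realizes the circuit, let $v$ be supported on even sites and satisfy $Av=0$ at the odd sites other than ports. Along a path, $v$ alternates in sign on the even sites. So its value next to the odd endpoint equals its value at the even endpoint times the sign of the path. The equation at an entry vertex then says that the value at the corresponding exit vertex is the signal of that node.

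\paragraph{Attenuators.}
Let $O$ be the ring of ten sites on the boundary of $\{0,1,2,3\}\times\{-1,0,1\}$. A \emph{stage} is the set $\{(-2,0),(-1,0)\}\cup O$. An \emph{attenuator} consists of the site $(-3,0)$ and the translates of a stage by $(6s,0)$, for $0\le s<\ell$. Its \emph{terminal} is $(-3,0)$ and its \emph{tail} is $(6\ell-3,0)$. At each port $i$ we place a rotated and translated attenuator whose tail is the port and which points away from the path of that port. The magnification leaves room for it. This completes $\Lambda$. The terminal $x_i$ has the parity of its port. Let $y_i$ be the neighbor of the port outside the attenuator.

Define $\chi_i$ on the sites of the $i$th attenuator that have the parity of $x_i$, starting from $\chi_i(x_i)=1$. If the value just before a stage is $z$, put $-z$ at $(-1,0)$. Put $\frac z2,-\frac z2,\frac z2,-\frac z2,\frac z2$ at $(0,1),(2,1),(3,0),(2,-1),(0,-1)$. The value before the next stage is then $z/2$. One checks that $A\chi_i$ vanishes on the attenuator, so
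\begin{equation}\label{eq:Achi}
A\chi_i=\eta\,e_{y_i}.
\end{equation}
Also $\sum\chi_i^2=1+\frac94\sum_{s<\ell}4^{-s}$ and $\sum\chi_i^4=1+\frac{21}{16}\sum_{s<\ell}16^{-s}$, which are the values claimed in (c).

\paragraph{Verification.}
Partition the nonterminals into \emph{cells}. Each ring is a cell. The other cells are pairs of adjacent sites: the two extra sites of each stage, consecutive pairs along each internal edge including its endpoints, and consecutive pairs in the interior of each arc. All cells have even size, so $|\Lambda|-m$ is even.

Order the cells in the direction from the even terminals to the odd terminals. Every edge between two cells joins an even site of the earlier cell to an odd site of the later one. So the block of $D$ that maps even sites to odd sites is block triangular. Its diagonal blocks are the number $1$ for a pair, and the identity plus a cyclic shift of order five for a ring. The inverse of the latter has entries $\pm1/2$. Hence this block of $D$ is inverted by forward substitution, which propagates an injected signal through the circuit. Signals do not grow in the attenuators, so all entries of the inverse are $O(w)$. The other block of $D$ is the transpose of this one. This proves (a).

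By \cref{eq:Achi}, $u_i=\chi_i-\eta D^{-1}e_{y_i}$. This proves (c) and the statement about the support. Since $Au_i$ is supported on the terminals,
\begin{equation}
(Au_i)(x_j)=\langle\chi_j,Au_i\rangle=\eta\,u_i(y_j).
\end{equation}
This vanishes if $i$ and $j$ have equal parity. By symmetry of $\langle u_j,Au_i\rangle$, it remains to consider even $i$ and odd $j$. Then $u_i$ equals $\eta$ at input port $i$ and vanishes at the other input ports. The sign of the last arc is opposite to its gain, so $u_i(y_j)$ is minus the output signal at $j$. Thus $u_i(y_j)=\eta B_{ij}$, which proves (b).
\end{proof}

\subsection{The interacting model}

We now fix the interaction and the unit of energy as
\begin{equation}\label{eq:scales}
U=\eta^{3/2},\qquad\tau=\eta^2/4 .
\end{equation}

\begin{proposition}\label{prop:embed}
Let $\Lambda$ be the region of \cref{lem:region}. There is an efficiently computable number $C_0$ such that the following hold when $p\eta^{1/4}$ is small.
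\begin{enumerate}
\item[(a)] For $|k|>m$ we have $E_k\ge C_0+1/p$. For $|k|\le m$,
\begin{equation}\label{eq:Ek}
E_k=C_0+\frac{3U}{40}\,|k|+\tau\Bigl(\lmin\bigl(K_{|k|}(B)\bigr)+O(p\eta^{1/2})\Bigr).
\end{equation}
\item[(b)] Let $H=H(\Lambda,U,\tau f)$ with $0<f\le1$, and let $i$ be even. The pair
\begin{equation}
\Bigl(\tau^{-1}\bigl(H-E_{\rm gs}-\tfrac{3U}{40}\bigr),\ 2c_{x_i\up}\Omega\Bigr)
\end{equation}
is $O(\sqrt{fm}+p\eta^{1/4}/f)$-close to $(K_1(B),d_{i\up}\Neel)$ below $\eta^{-1/4}$.
\end{enumerate}
\end{proposition}

\begin{proof}
After the gauge transformation $c_x\to(-1)^xc_x$, the hopping matrix in \cref{eq:H} is $+A$. We treat both parts together, with $h=\tau f$ and $0\le f\le1$.

\paragraph{One-particle structure.}
Let $\Pi$ project onto the span of the $u_i$, and let $\bar\Pi=1-\Pi$. The Gram matrix of the $u_i$ is $G=4+O(p\eta)$, and it does not mix parities. So the vectors $\varphi_i=\sum_j(G^{-1/2})_{ji}u_j$ are real and orthonormal, each is supported on one sublattice, and by \cref{lem:region},
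\begin{equation}\label{eq:phi}
\varphi_i=\tfrac12\chi_i+O(p\eta),\qquad\langle\varphi_i,A\varphi_j\rangle=\tau B_{ij}+O(p\eta^3),\qquad\|A\Pi\|\le p\eta^2 .
\end{equation}

We claim that $\bar A=\bar\Pi A\bar\Pi$ is gapped on the range of $\bar\Pi$. Let $v$ be in this range, and write $v=\sum_iv(x_i)u_i+v'$, where $v'$ vanishes on the terminals. Since $v$ is orthogonal to the sum, $\|v'\|\ge\|v\|$. On the nonterminals $Av$ equals $Dv'$, so $\|Av\|\ge\|v\|/p$. Subtracting $\|\Pi Av\|\le p\eta^2\|v\|$ gives $\|\bar Av\|\ge\|v\|/p$, with a larger $p$.

Multiplication by $(-1)^x$ commutes with $\Pi$ and anticommutes with $\bar A$. Hence the projectors $\Pi_\pm$ onto the positive and negative eigenspaces of $\bar A$ have equal diagonals, and
\begin{equation}\label{eq:sea}
(\Pi_-)_{xx}=\tfrac12-\tfrac12\sum_i\varphi_i(x)^2 .
\end{equation}

\paragraph{Freezing the Fermi sea.}
Let $H_0$ be the second quantization of $\bar A$ minus its ground energy $E_{\rm sea}$. It is positive semidefinite, with gap at least $1/p$. Its kernel consists of the states in which the range of $\Pi_-$ is filled for both spins, the range of $\Pi_+$ is empty, and the modes $d_{i\sigma}=\sum_x\varphi_i(x)c_{x\sigma}$ are arbitrary. By \cref{eq:sea}, the sea holds $|\Lambda|-m$ electrons. So $k$ holes in $\Lambda$ correspond to $m-k$ electrons in the modes $d_{i\sigma}$.

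The remainder $V=H-H_0-E_{\rm sea}$ has norm at most $pU$. A sector with $|k|>m$ does not meet the kernel, so its energies are at least $E_{\rm sea}+1/p$. In the other sectors we take a first-order step, whose error is $O(pU^2)=O(p\eta^3)$.

To compute $PVP$, note from \cref{eq:sea} that the compression of $n_{x\sigma}-\frac12$ is
\begin{equation}
\sum_{i,j}\varphi_i(x)\varphi_j(x)\bigl(d^\dagger_{i\sigma}d_{j\sigma}-\tfrac12\delta_{ij}\bigr).
\end{equation}
The projector $P$ is a product of one projector for each spin. So the compression of the interaction at $x$ is the product of this expression over the two spins. Replace $\varphi_i$ by $\chi_i/2$, at a total cost of $O(pU\eta)$. The $\chi_i$ have disjoint supports, and $\sum_x(\chi_i(x)/2)^4=3/20+O(\eta^2)$. Writing $n_{i\sigma}=d^\dagger_{i\sigma}d_{i\sigma}$, we obtain
\begin{equation}\label{eq:eff}
PVP=\frac{3U}{20}\sum_i\bigl(n_{i\up}-\tfrac12\bigr)\bigl(n_{i\dn}-\tfrac12\bigr)
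+\tau\Bigl(\sum_{i,j,\sigma}B_{ij}d^\dagger_{i\sigma}d_{j\sigma}-fZ\Bigr)+O(p\eta^{5/2}),
\end{equation}
where $Z=\sum_i(-1)^i(n_{i\up}-n_{i\dn})$. In units of $\tau$, the errors so far are $O(p\eta^{1/2})$.

\paragraph{Removing double occupancy.}
With $k\ge0$ holes, the first sum in \cref{eq:eff} equals $-m/4+k/2$ plus the number of doubly occupied sites. In units of $\tau$ its coefficient is $\frac35\eta^{-1/2}$. Another first-order step, with error $O(p\eta^{1/2})$, therefore leaves $K_k(B)-fZ$. With $f=0$ and $C_0=E_{\rm sea}-3Um/80$, this proves (a) for $k\ge0$. Particle-hole symmetry gives $E_{-k}=E_k$.

Now let $f>0$. We may assume that $p\eta^{1/4}/f$ is small, since otherwise (b) is trivial. Each hole or extra electron costs about $3U/40$, which is much larger than $p\tau$. So the ground state has $k=0$. In that sector the effective Hamiltonian is $-fZ$, which has the unique ground state $\Neel$ and gap $2f$. Hence $E_{\rm gs}=C_0+\tau\,O(fm)$. Up to a phase, $\Omega$ is within $O(p\eta^{1/2}/f)$ of the product of the sea with $\Neel$.

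By \cref{eq:phi}, $Pc_{x_i\up}P=\frac12d_{i\up}+O(p\eta)$, and $d_{i\up}\Neel$ has no doubly occupied site. Apply \cref{lem:step}(b) to the two steps in the sector $k=1$. Then remove the term $fZ$ and the shift $O(fm)$ by \cref{lem:intertwine}. This proves (b).
\end{proof}

\section{Hardness of the ground energy}\label{sec:qma}

Cubitt and Montanaro~\cite{CM} proved that estimating the lowest eigenvalue of $\sum_{i<i'}g_{ii'}\bS_i\cdot\bS_{i'}$, with polynomially bounded real couplings on an arbitrary graph, is QMA-complete. A standard mediator makes the graph bipartite.

\begin{lemma}\label{lem:bip}
Estimating the lowest eigenvalue of a bipartite Heisenberg Hamiltonian is QMA-hard.
\end{lemma}

\begin{proof}
Put all spins of the given instance in $I$. For each pair $i<i'$, add new spins $u\in I$ and $v\in J$. Add $\bS_u\cdot\bS_v+\frac34$ to $H_0'$, and add $(\bS_i-2g_{ii'}\bS_{i'})\cdot\bS_v$ to $V_2$. The kernel of $H_0'$ has every pair $u,v$ in the singlet, in which $\langle S_v^a\rangle=0$ and $\langle S^a_vS^b_v\rangle=\delta_{ab}/4$. A second-order step gives the sum over pairs of $-\frac14(\bS_i-2g_{ii'}\bS_{i'})^2$, which is $g_{ii'}\bS_i\cdot\bS_{i'}$ plus a constant.
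\end{proof}

\begin{proof}[Proof of \cref{thm:QMA}]
A verifier can measure the particle number of a witness and then run phase estimation, so the problem is in QMA. For hardness, apply \cref{prop:hole} to an instance $K$ of \cref{lem:bip}, and apply \cref{prop:embed} to the resulting matrix $B$. This gives
\begin{equation}
E_1=C_0+\frac{3U}{40}+\tau M\Bigl(C+\lmin(K)+O(\varepsilon+p\eta^{1/2})\Bigr).
\end{equation}
Choose $\varepsilon$ and then $\eta$ so that the error is less than a third of the promise gap of $K$. The constants are efficiently computable, and $\tau M$ is at least inverse polynomial.
\end{proof}

\begin{proof}[Proof of \cref{cor:variants}]
Containment in QMA is proved as before. Let $\Lambda$ and $U$ be the instance just constructed. Note that $|\Lambda|$ is even.

(i) Up to a constant, the ground energy is $\min_k(E_k-\mu k)$. Take $\mu=3U/40+\tau\mu_0$. By \cref{prop:embed}(a), the sectors with $k<0$ or $k>m$ lie far above the sector $k=0$. Among the others, the minimum is at $k=1$ by \cref{eq:Ek} and \cref{prop:hole}(c). So the ground energy determines $E_1$.

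(ii) Let $\mu=3U/40$, and call $E_j-E_0-\mu j$ the \emph{cost} of placing $j$ holes in a region. By \cref{prop:embed}(a), for small $\eta$ the cost in $\Lambda$ is at least $-U/1000$ for every integer $j$, and at most $U/1000$ for $j=1$. For an isolated site the cost is $U|j|/2-\mu j$, which is smallest at $j=0$.

A path of $15$ sites has one zero mode, with amplitude $\pm8^{-1/2}$ on eight sites, and a constant gap to its other modes. The computation leading to \cref{eq:eff} gives $E_{\pm1}-E_0=U/16+O(U^2)$ for this path, while $E_j-E_0$ is at least a positive constant for $|j|\ge2$. So its cost is smallest at $j=1$, with margin $U/80-O(U^2)$.

Let $N=16|\Lambda|+\lceil1/\delta\rceil$ and $k=\lfloor\delta N\rfloor$. Form a region of $N$ sites from $\Lambda$, from $k-1$ such paths, and from isolated sites, with all components mutually nonadjacent. Any distribution of $k$ holes other than one in $\Lambda$ and one in each path moves some small component away from its optimum. This raises the cost by at least $U/100$, while the cost in $\Lambda$ falls by at most $U/500$. So the lowest energy with $k$ holes is $E_1$ of $\Lambda$ plus a sum of energies of systems of constant size.

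(iii) By spin rotation symmetry, $E_1$ is attained with $(N_\up,N_\dn)=(|\Lambda|/2-1,\,|\Lambda|/2)$, for either sign of $U$. The transformation $c_{x\dn}\to(-1)^xc^\dagger_{x\dn}$ preserves this sector and reverses the sign of $U$.

Finally, the charge gap equals $2(E_1-E_0)$, and $E_0=C_0+\tau\,O(p\eta^{1/2})$ by \cref{eq:Ek}.
\end{proof}

\section{Photoemission is BQP-complete}\label{sec:bqp}

\subsection{Computing from the N\'eel state}

Every problem in BQP is decided by a circuit that acts on $\ket{0\cdots0}$, consists of real one-qubit gates and controlled-$Z$ gates, and has acceptance probability $p_{\rm acc}\ge0.9$ or $p_{\rm acc}\le0.1$. To see this, start from Hadamard, $T$ and controlled-$Z$ gates, and store real and imaginary parts in one extra qubit. A $T$ gate becomes a controlled real rotation, which is a product of two real rotations and two controlled-$Z$ gates.

\begin{lemma}\label{lem:circuit}
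From such a circuit we can efficiently compute a bipartite Heisenberg Hamiltonian $K$ and numbers $a,b,\omega$, with $b-a$ and $\omega$ at least inverse polynomial, such that $\alpha_K(\Neel;a)\ge0.9\,\omega$ if the circuit accepts, and $\alpha_K(\Neel;b)\le0.4\,\omega$ if it rejects.
\end{lemma}

\begin{proof}
Let the circuit have $R$ gates, the last being the identity on the output qubit. For gate $g$, let $q_g$ be the qubit it acts on and let $u_g$ be its $2\times2$ matrix. If gate $g$ is a controlled-$Z$, let $q_g$ be one of its two qubits and put $u_g=1$. Let $\sigma_q(g)$ be the number of $g'\le g$ with $q_{g'}=q$.

\paragraph{Registers.}
For each qubit $q$, take a \emph{data register} with states $(\sigma,z)$, where $0\le\sigma\le\sigma_q(R)$ is a counter and $z$ is a bit. Take also a \emph{clock register} with counter $0\le g\le R$. If gate $g$ is a controlled-$Z$, the clock has four states $(g,y,y')$ with this counter, labeled by two bits. Otherwise it has one. The initial state has all counters and bits equal to zero.

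We give each register a real symmetric Hamiltonian. The clock hops between every state with counter $g-1$ and every state with counter $g$. The amplitude is $-(-1)^{yy'}$ if the latter state is $(g,y,y')$, and $-1$ otherwise. For each $g$, register $q=q_g$ hops between $(\sigma_q(g)-1,z)$ and $(\sigma_q(g),z')$ with amplitude $-(u_g)_{z'z}$. The output register has potential $-1$ on the state with maximal counter and bit $1$.

Call a configuration with clock counter $g$ \emph{legal} if it meets two conditions. First, each register $q$ has counter $\sigma_q(g)$, except that $q_g$ may also be one behind. Second, in a clock state $(g,y,y')$, the bits $y,y'$ agree with the bits of the two qubits of gate $g$. Each constraint involves only the clock and one data register. We add $\Delta$ times the number of violated constraints and take a first-order step.

A legal configuration is specified by the data bits and by the sum $s\in\{0,\dots,2R\}$ of all counters. The only hops between legal configurations are a clock hop between $s=2g-2$ and $s=2g-1$, and a hop of register $q_g$ between $s=2g-1$ and $s=2g$. Each acts unitarily on the bits, and together they apply gate $g$. We conjugate away these unitaries, as usual for Feynman's clock~\cite{Fey}. The Hamiltonian becomes a direct sum, over output strings, of paths with $r=2R+1$ sites and hopping $-1$. The paths of accepting strings have potential $-1$ at the last site.

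An accepting path has ground vector proportional to $\sin\frac{\pi(s+1)}{2r+1}$ and ground energy $a_0=-2\cos\frac\pi{2r+1}$. Its next energy is $-2\cos\frac{3\pi}{2r+1}$. This exceeds the ground energy $b_0=-2\cos\frac\pi{r+1}$ of a rejecting path. So for $a_0\le E<b_0$, the initial state has amplitude
\begin{equation}\label{eq:omega}
\omega\sqrt{p_{\rm acc}},\qquad\text{where}\quad\omega=\frac2{\sqrt{2r+1}}\sin\frac\pi{2r+1},
\end{equation}
below $E$. It remains to realize the register Hamiltonian, including its penalty terms, in the form \cref{eq:heis}.

\paragraph{From registers to spins.}
Take one spin for each state of each register. A data register is in a given state if the corresponding spin is $\up$ and its other spins are $\dn$. For the clock we exchange $\up$ and $\dn$. Let $I$ and $J$ be the sets of spins that are $\dn$ and $\up$ in the initial state, so that this state is $\Neel$. The spins of noninitial data states lie in $I$, and those of noninitial clock states lie in $J$.

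Hopping within a register is a combination of terms $S_a^+S_b^-+S_a^-S_b^+$. The penalty is a combination of products of a clock-state projector and a data-state projector. The projectors of a register sum to one, so we can eliminate those of the initial states. The penalty then consists of fields $S_a^z$ and of terms $S^z_aS^z_b$ with a data spin $a\in I$ and a clock spin $b\in J$. All these terms preserve the encoded subspace. We convert them into Heisenberg couplings between $I$ and $J$ in four steps.

\begin{enumerate}
\item \emph{Hopping between $I$ and $J$.} Replace $S_a^+S_b^-+S_a^-S_b^+$ by $2\,\bS_a\cdot\bS_b$. On the encoded subspace, the extra term $2S_a^zS_b^z$ is an affine function of $S_a^z$ and $S_b^z$, because $a$ and $b$ belong to one register. We cancel it with fields.

\item \emph{Diagonal couplings.} Replace each clock-data term $S_a^zS_b^z$ by $\bS_a\cdot\bS_b$. Let $H_0$ be $\Delta$ times the total $S^z$ of the clock minus its initial value. The new terms change this total by $\pm1$, so a first-order step removes them.

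\item \emph{Hopping within $I$ or within $J$.} For a hopping term between $a,b\in I$, add a new spin $v\in J$. Add $\frac12-S_v^z$ to $H_0'$, and add $(\bS_a+\gamma\bS_b)\cdot\bS_v-\frac12(S^z_a+\gamma S^z_b)$ to $V_2$. A second-order step produces
\begin{equation}
-\tfrac14(S_a^-+\gamma S_b^-)(S_a^++\gamma S_b^+).
\end{equation}
This is hopping with the arbitrary real amplitude $-\gamma/4$, plus a constant and fields that we cancel. For $a,b\in J$, exchange the roles of $\up$ and $\dn$. We treat all such terms in a single step.

\item \emph{Fields.} Add $n_0$ spins to $J$, with total spin $\mathbf X$, and $n_0$ spins to $I$, with total spin $\mathbf Y$. Replace a field $h_aS_a^z$ by $\frac{2h_a}{n_0}\bS_a\cdot\mathbf X$ if $a\in I$, and by $-\frac{2h_a}{n_0}\bS_a\cdot\mathbf Y$ if $a\in J$. On a unit vector in which the new spins have their N\'eel values, this changes the action of the Hamiltonian by at most $\sum_a|h_a|/\sqrt{n_0}$ in norm. So \cref{lem:intertwine} applies for a polynomially large $n_0$.
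\end{enumerate}

In steps 2 and 3 the N\'eel state lies in the kernel of $H_0$, so \cref{lem:step}(a) applies. Choose all errors much smaller than $\omega$ and $b_0-a_0$. Let $a$ and $b$ trisect $[a_0,b_0]$, shifted by the accumulated constants. The claim follows from \cref{eq:omega}, since $\sqrt{0.9}>0.94$ and $\sqrt{0.1}<0.32$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of \cref{thm:BQP}]
For hardness, take $K,a,b,\omega$ from \cref{lem:circuit}, and let $\varepsilon$ be a small multiple of $\min\{\omega,b-a\}$. Apply \cref{prop:hole}(b) with $\Gamma=|b|+1$. Then apply \cref{prop:embed}(b) with $i=o$, choosing first $f$ and then $\eta$ so that its error is at most $\varepsilon$ and its cutoff exceeds $M(|C|+|b|+1)$. For $a\le E\le b$, put
\begin{equation}
\hat E=\frac{3U}{40}+\tau M(C+E).
\end{equation}
Composing the two propositions gives
\begin{equation}
\kappa\,\alpha_K(\Neel;E-2\varepsilon)-2\varepsilon\ \le\ 2\sqrt{\mathcal A_{x_o}(\hat E)}\ \le\ \kappa\,\alpha_K(\Neel;E+2\varepsilon)+2\varepsilon .
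\end{equation}
If the circuit accepts, the middle quantity is at least $0.8\,\kappa\omega$ at $E=a+2\varepsilon$. If it rejects, the middle quantity is at most $0.5\,\kappa\omega$ at $E=b-2\varepsilon$. Both promise gaps, as well as $U$ and $h=\tau f$, are at least inverse polynomial.

For containment we use the following result~\cite[Theorem~2 and Section~1.2]{RMZT}: the repulsive Hubbard model on a bipartite graph, in a staggered field of strength $h'>0$, has a spectral gap of at least $h'/8$ above its unique ground state. For polynomially large $h'$, this ground state is inverse-polynomially close to the N\'eel product state on $\Lambda$. Lowering $h'$ to $h$ adiabatically~\cite{JRS} therefore prepares $\Omega$ in polynomial time.

Phase estimation on $\Omega$ gives $E_{\rm gs}$ to within $(b-a)/10$. On a fresh copy, measure $n_{x\up}$. If the outcome is $1$, apply the unitary $c_{x\up}+c^\dagger_{x\up}$ and estimate the energy to within $(b-a)/10$. Consider the event that the outcome is $1$ and the estimated excitation energy is below $(a+b)/2$. Up to an arbitrarily small inverse polynomial, its probability lies between $\mathcal A_x(a)$ and $\mathcal A_x(b)$. Polynomially many repetitions therefore decide the problem.
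\end{proof}

\end{document}
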